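\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{eps}[definition]{Examples}}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\vX}{\mathfrak{X}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf Rigidity of singular foliations with compact holonomy covers}
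\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We show that a singular foliation of a closed manifold is rigid whenever its holonomy covers are compact and have vanishing first Betti number: every nearby singular foliation is diffeomorphic to it, as a module of vector fields.

For the foliation defined by a compact Lie groupoid we show that infinitesimal rigidity implies rigidity. The perturbed generators are only required to be involutive, with nearby structure functions. They need not come from a Lie algebroid, and no restriction is placed on the dimensions of their leaves. For a large class of groupoids, which includes all non-transitive actions of compact connected groups, the vanishing of the first Betti number of the source fibres is necessary and sufficient.

These results extend to singular foliations the stability theorem of Epstein--Rosenberg and Hamilton, in the $C^\infty$ topology.
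\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\noindent\textbf{Background and motivations.}

A singular foliation on a manifold $M$ is a locally finitely generated, involutive module $\cF$ of compactly supported vector fields. Androulidakis and Skandalis \cite{AS} attached to it a holonomy groupoid $H$, whose source fibres $H_x$ are called the \emph{holonomy covers} of the leaves. Androulidakis and Zambon \cite{AZ1} reduced the smoothness of $H_x$ to a property of the essential isotropy group, and Debord \cite{De} proved that $H_x$ is always smooth. The purpose of this analysis, as explained in \cite{AZ1}, was to carry the stability theory of foliations over to the singular case.

For regular foliations this theory begins with the theorems of Reeb and Thurston \cite{Th} on a single compact leaf. Its global form is a rigidity theorem, due to Langevin--Rosenberg \cite{LR} for fibrations and to Epstein--Rosenberg \cite{ER} and Hamilton \cite{Ha} in general. Suppose that a foliation of a closed manifold has compact leaves with finite holonomy, and that its generic leaf has zero first Betti number. Then every nearby foliation is diffeomorphic to it. The hypothesis on the Betti number expresses the vanishing of Heitsch's deformation cohomology \cite{He}. A version for one-parameter families, proved with groupoids, is in \cite{dHF1}.

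For singular foliations the infinitesimal side has been developed. An analogue of Heitsch's class was defined in \cite{AZ2}, for deformations that preserve the isomorphism type of the module. Monnier and Zung \cite{MZ} studied a local deformation cohomology based on Nambu structures, and put forward the rigidity problem. The nonlinear results that we know of are of three kinds.
\begin{itemize}
\item Results on a single leaf. Crainic and Fernandes \cite{CF} give a criterion for a compact leaf of a Lie algebroid to persist, and Singh \cite{Si} treats fixed points of Lie $n$-algebroids and of singular foliations. Reeb stability for singular Riemannian foliations is studied in \cite{dMSS}.
\item Results in which the perturbation is assumed to be again an action of a compact group \cite{Pa}, or a compact Lie groupoid \cite{CMS,dHF2}.
\item M\u{a}rcu\c{t}'s rigidity theorem for Poisson structures \cite{Ma}, which uses the Jacobi identity and the vanishing of a second cohomology group.
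\end{itemize}
None of these identifies a general perturbation of a singular foliation. There are two difficulties. The structure functions of a perturbed module need not satisfy the Jacobi identity, so there is no Lie groupoid to average over. Also, the equation to be solved does not have constant rank, and the dimensions of the leaves might jump under perturbation.

\vspace{2mm}
\noindent\textbf{Results.}

We prove rigidity theorems for singular foliations as a whole. The manifold $M$ is closed, and convergence is in the $C^\infty$ topology.
\begin{itemize}
\item Assume that every holonomy cover of $\cF$ is compact and satisfies $H^1(H_x;\R)=0$. If $\cF_n\to\cF$, then for large $n$ there are diffeomorphisms $\varphi_n\to\id$ with $(\varphi_n)_*\cF=\cF_n$ (Thm.~\ref{thm:hol}).
\end{itemize}
Here $\cF_n\to\cF$ means that generators and structure functions converge and that redundant generators stay redundant (Def.~\ref{def:conv}). Regular foliations whose tangent bundles converge are a special case.

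When $\cF$ comes from a compact Lie groupoid, the condition on redundant generators can be dropped. Let $A$ be the Lie algebroid of a compact, source-connected Lie groupoid, let $\cF$ be its foliation, and put $\cN=\vX(M)/\cF$.
\begin{itemize}
\item Assume that $H^1(A,\cN)=0$. Then every anchor and bracket on $A$ close to the given ones, for which the anchor preserves brackets, define a foliation diffeomorphic to $\cF$ (Thm.~\ref{thm:grp}). The hypothesis holds if the source fibres have zero first Betti number.
\item If $M$ is connected, the groupoid is not transitive, and a principal isotropy group acts trivially on the first cohomology of the source fibre, then rigidity, infinitesimal rigidity and the vanishing of that cohomology are equivalent (Thm.~\ref{thm:iff}).
\end{itemize}
For instance, a small involutive perturbation of the generators of an action of a compact semisimple group always generates the module of a conjugate action (Cor.~\ref{cor:group}). Rigidity depends on the holonomy covers and not just on the leaves. The actions of $SU(2)$ and $U(2)$ on $S^4$ have the same orbits, but only the first foliation is rigid (Ex.~\ref{eps}).

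The proof replaces the equation of non-constant rank by a determined elliptic system on a holonomy cover. This system has a Yang--Mills term and a gauge-fixing term. Involutivity gives a Bianchi identity, which forces a solution of the elliptic system to solve the original equation, up to a finite-dimensional obstruction. This scheme is Kuranishi's \cite{Ku}, and the gauge term is in the spirit of DeTurck \cite{DT}. A related use of the Yang--Mills operator occurs in the work of Min-Oo and Ruh \cite{MR} on almost Lie group structures. What is specific to our setting is that the curvature need not vanish: we only force its image under the anchor to vanish. For this reason neither the Jacobi identity nor second cohomology plays any role.

\vspace{2mm}
\noindent\textbf{Organization of the paper.} In \S\ref{sec:pres} we define perturbations and rigidity. In \S\ref{sec:model} we describe the linear model around a leaf and compute $H^1(A,\cN)$. The analytic part is \S\ref{sec:local}, where perturbations of the linear model are straightened. In \S\ref{sec:global} we glue the local solutions and prove the two rigidity theorems. The converse and examples are in \S\ref{sec:ex}, and \S\ref{sec:out} lists some remaining questions.

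\vspace{2mm}
\noindent\textbf{Notation.} We write $\vX(M)$ for the vector fields on $M$, $I_x$ for the ideal of functions vanishing at $x$, and $\cF_x=\cF/I_x\cF$. The isotropy group of $H$ at $x$ is $H_x^x$, and $H_L$ is the restriction of $H$ to a leaf $L$. Lie groupoids are Hausdorff. Spaces of smooth objects carry the $C^\infty$ topology. In statements about sequences we freely discard finitely many terms.

\section{Foliations and their perturbations}\label{sec:pres}

In this section we describe a foliation by generators and structure functions, and say when two foliations are close.

\subsection{Presentations}

\begin{definition}
An \emph{almost Lie structure} $\mu=(\rho,[\cdot,\cdot])$ on a vector bundle $A\to M$ consists of a bundle map $\rho\colon A\to TM$ and a skew-symmetric $\R$-bilinear bracket on sections such that
\[
[\sigma,g\tau]=g[\sigma,\tau]+(\rho\sigma)(g)\,\tau,\qquad \rho[\sigma,\tau]=[\rho\sigma,\rho\tau]
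\]
for all sections $\sigma,\tau$ and functions $g$. We call $\mu$ a \emph{presentation} of the foliation $\cF_\mu=\rho(C_c^\infty(M;A))$.
\end{definition}

The Jacobi identity is not required. In a local frame, $\mu$ is a list of vector fields $X_i$ and functions $c_{ij}^k=-c_{ji}^k$ with $[X_i,X_j]=\sum_k c_{ij}^kX_k$. We write $\mu_n\to\mu$ when these converge. Every foliation of a closed manifold has a presentation on a trivial bundle, obtained by choosing generators and structure functions; see \cite{LLR} for background.

An automorphism $\Psi$ of the vector bundle $A$, covering a diffeomorphism $\psi$, pulls $\mu$ back to a structure $\Psi^*\mu$ with anchor $d\psi^{-1}\circ\rho\circ\Psi$.

\begin{definition}\label{def:rigidpres}
Let $M$ be closed. A presentation $\mu$ is \emph{rigid} if for every sequence of almost Lie structures $\mu_n\to\mu$ there are automorphisms $\Psi_n\to\id$ of $A$ such that
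\begin{equation}\label{eq:conj}
\rho_n\circ\Psi_n=d\psi_n\circ\rho .
\end{equation}
\end{definition}

Eq.~\eqref{eq:conj} implies $(\psi_n)_*\cF_\mu=\cF_{\mu_n}$. The topology is metrizable, so a rigid $\mu$ has a neighbourhood in which every structure presents a foliation diffeomorphic to $\cF_\mu$.

\subsection{Convergence of foliations}

Some care is needed to obtain a notion that refers to $\cF$ alone. For any vector field $Y$, the generators $Y/n$ tend to $0$, yet the constant sequence $\langle Y\rangle$ should not converge to the zero foliation. The trouble is that a redundant generator has ceased to be redundant.

Given $\mu_n\to\mu$, call a section $\sigma$ of $A$ a \emph{persistent relation} if it is a limit of sections $\sigma_n$ with $\rho_n\sigma_n=0$. Persistent relations form a $C^\infty(M)$-module $\Sigma$, on which $\rho$ vanishes. This module does not change if $\mu_n$ is replaced by $\Psi_n^*\mu_n$ with $\Psi_n\to\id$.

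The anchor induces a surjection $A_x\to\cF_x$. Its kernel consists of the values at $x$ of the sections killed by $\rho$, and so records the generators that are redundant near $x$.

\begin{definition}\label{def:conv}
Let $M$ be closed. We write $\cF_n\to\cF$ if these foliations have presentations $\mu_n\to\mu$ on one vector bundle $A$ such that
\[
\ker(A_x\to\cF_x)=\{\sigma(x):\sigma\in\Sigma\}\qquad\text{for all }x\in M .
\]
The foliation $\cF$ is \emph{rigid} if, whenever $\cF_n\to\cF$, there are diffeomorphisms $\varphi_n\to\id$ with $(\varphi_n)_*\cF=\cF_n$.
\end{definition}

Thus $\cF_n$ is generated, near each point, by a perturbation of a minimal set of generators of $\cF$. Only the redundancy of generators is required to persist, and not the other relations among them. For a regular foliation presented by its tangent bundle the displayed condition is empty.

\subsection{Deformation cohomology}

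Let $A$ be a Lie algebroid with foliation $\cF$. It acts on $\cN=\vX(M)/\cF$ through the Bott connection $\sigma\cdot Z=[\rho\sigma,Z]$. We denote by $H^\bullet(A,\cN)$ the cohomology of the corresponding Chevalley--Eilenberg complex
\[
C^\infty(M;\wedge^\bullet A^*\otimes TM)\,\big/\,\rho\, C^\infty(M;\wedge^\bullet A^*\otimes A).
\]
For a smooth path of almost Lie structures starting at the given one, differentiating $\rho[\sigma,\tau]=[\rho\sigma,\rho\tau]$ shows that $\dot\rho$ is a $1$-cocycle. The paths obtained by pulling back along automorphisms of $A$ give the coboundaries. So $H^1(A,\cN)=0$ is the infinitesimal form of Def.~\ref{def:rigidpres}. For a regular foliation this group is Heitsch's.

\section{The linear model around a leaf}\label{sec:model}

Here we recall the model that occurs both for compact groupoids and for compact holonomy covers, and we reduce infinitesimal rigidity to an algebraic condition on it.

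\subsection{The model}\label{sub:model}

Let $P$ be a closed connected manifold with a free right action of a compact Lie group $K$. Let $\kk$ be the Lie algebra of $K$, and let $V$ be a Euclidean $K$-module. Put $L=P/K$ and $N=P\times_KV$. We denote by $\pi\colon N\to L$ the projection, and by $q\colon P\times V\to N$ the quotient by the action $(p,v)g=(pg,g^{-1}v)$. For $y\in\kk$, let $y_P$ be its fundamental vector field on $P$. The kernel of $dq$ consists of the vectors
\[
y_\Delta=(y_P,-y\cdot v).
\]

The \emph{linear model} is the Lie algebroid $A_0=(TP\times V)/K$ over $N$, with anchor $\rho_0[Y,v]=dq(Y,0)$. The $K$-invariant vector fields on $P$ define sections that span $A_0$, and their bracket is the Lie bracket. We call this structure $\mu_0$. Its leaves are the compact manifolds $q(P\times\{v\})$. Let $B_i\subset V$ be the open ball of radius $i$, and put $N_i=q(P\times B_i)$.

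Fix a $K$-invariant metric on $P$, and let $\cH\cong H^1(P;\R)$ be the $K$-module of harmonic $1$-forms. We consider the following condition:
\begin{quote}
$(\star)$ Every equivariant polynomial map $e\colon V\to\cH\otimes V$ has the form $e(v)=b(v)\cdot v$ for an equivariant polynomial map $b\colon V\to\cH\otimes\kk$.
\end{quote}
It holds trivially if $H^1(P;\R)=0$.

We will use the following theorem \cite{Po}. If $V',V''$ are modules over a compact Lie group, then the equivariant polynomial maps $V'\to V''$ form a finitely generated module over the invariant polynomials. Moreover, any generators of this module also generate the smooth equivariant maps over the smooth invariant functions.

\subsection{The model of a groupoid and the model of a foliation}\label{sub:two}

\begin{enumerate}
\item[a)] Let $\cG$ be a compact source-connected Lie groupoid over $M$, and let $x\in M$. Take for $P$ the source fibre at $x$, for $K$ the isotropy group, and for $V$ the normal space to the orbit. By the linearization theorem of Weinstein and Zung, in the form \cite[Cor.~2]{CS}, the orbit has an invariant neighbourhood over which $\cG$ is isomorphic to $(P\times P\times V)/K$. Over this neighbourhood the Lie algebroid of $\cG$ is $(A_0,\mu_0)$.

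\item[b)] Let $\cF$ be a foliation, and suppose that the holonomy cover $P=H_x$ is compact. Then the leaf $L$ through $x$ is compact, hence embedded. By \cite{AZ1,De}, $H_L$ is a source-connected Lie groupoid integrating the transitive Lie algebroid $A_L=\bigcup_{y\in L}\cF_y$. Thus $A_L=TP/K$ with $K=H_x^x$. By \cite[\S3, \S4]{AZ2}, linear holonomy is a representation of $H_L$ on the normal bundle of $L$, which differentiates to the Bott connection. Let $V$ be the normal space at $x$. Then the normal bundle is $N$, we have $A_0=\pi^*A_L$, and $\rho_0$ sends the class of $X\in\cF$ to the linear part of $X$ along $L$. We call this the \emph{linear model of $\cF$ at $L$}.
\end{enumerate}

\begin{prop}\label{prop:H1}
Let $A$ be the Lie algebroid of a compact source-connected Lie groupoid. Then $H^1(A,\cN)=0$ if and only if the model at every orbit satisfies $(\star)$.
\end{prop}

\begin{proof}
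We first compute the cohomology over $N$. Since $d\pi\circ\rho_0$ maps onto $TL$, every vector field on $N$ is congruent, modulo the image of $\rho_0$, to one of the form $dq(0,z)$ with $z\colon P\times V\to V$ equivariant. If $dq(0,z)=\rho_0\tau$, then $\tau$ lies in the kernel of $d\pi\circ\rho_0$. Hence $\tau=y_P$ for an equivariant map $y\colon P\times V\to\kk$, and $z=y\cdot v$. Also $[\rho_0Y,dq(0,z)]=dq(0,Yz)$ for every invariant vector field $Y$ on $P$.

The complex over $N$ therefore consists of the equivariant families, parametrized by $v$, of $V$-valued forms on $P$, modulo the families $y\cdot v$ with $y$ an equivariant family of $\kk$-valued forms. Its differential is the de Rham differential of $P$. The Hodge decomposition on $P$ is equivariant and commutes with $y\mapsto y\cdot v$. So the first cohomology over $N$ is the cokernel of
\begin{equation}\label{eq:coker}
C^\infty(V,\cH\otimes\kk)^K\to C^\infty(V,\cH\otimes V)^K,\qquad b\mapsto b\cdot v .
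\end{equation}

The differential commutes with multiplication by functions that are constant on orbits. Suppose that $(\star)$ holds at every orbit. Then \eqref{eq:coker} is onto, by the theorem quoted in \S\ref{sub:model}. Local primitives of a cocycle can be glued with an invariant partition of unity, so $H^1(A,\cN)=0$.

Conversely, let $H^1(A,\cN)=0$ and let $e$ be a homogeneous equivariant polynomial map. Take a radial bump function $\chi$ equal to $1$ near $0$. Then $\chi e$ extends by zero to a cocycle on $M$, so it lies in the image of \eqref{eq:coker}. Comparing Taylor expansions at $0$ gives $(\star)$.
\end{proof}

\section{Straightening a perturbation of the model}\label{sec:local}

This section proves the local form of our results. Part b) below is what allows gluing.

Let $\mu$ be an almost Lie structure on $A_0$ over $\overline N_4$. A \emph{straightening} of $\mu$ is a fibrewise invertible bundle map $\Phi\colon A_0|_{\overline N_2}\to A_0|_{N_3}$, covering an embedding $\varphi$ with $L\subset\varphi(N_1)$, such that
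\[
\rho\circ\Phi=d\varphi\circ\rho_0 .
\]
Then $\varphi$ maps each leaf of $\mu_0$ in $\overline N_2$ onto a compact connected submanifold whose tangent spaces are the images of $\rho$, that is, onto a leaf of $\mu$.

\begin{thm}\label{thm:local}
Assume $(\star)$. There is an open neighbourhood $\cU$ of $\mu_0$, in the space of almost Lie structures on $A_0|_{\overline N_4}$, with the following properties.
\begin{enumerate}
\item[a)] Every $\mu\in\cU$ has a straightening $\Phi$.
\item[b)] This straightening can be chosen so that the following holds. Let $\mu_n\to\mu$, with $\mu_n=\mu$ over an open set $U$ for all $n$. Let $C\subset U$ be a compact set such that $\varphi^{-1}(C)$ is a union of leaves of $\mu_0$. Then the $\mu_n$ have straightenings $\Phi_n\to\Phi$ that agree with $\Phi$ over a neighbourhood of $\varphi^{-1}(C)$ independent of $n$.
\end{enumerate}
\end{thm}

The sets $U$ and $C$ may be empty.

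\subsection{The structure equations}

We first normalize $\mu$. Put $\varpi=d\pi\circ\rho$ and $\varpi_0=d\pi\circ\rho_0$, and fix a complement $A_1$ to $\ker\varpi_0$ in $A_0$. For $\mu$ near $\mu_0$ the map
\[
j=\id+(\varpi|_{A_1})^{-1}(\varpi_0-\varpi)
\]
is an automorphism of $A_0$ with $\varpi j=\varpi_0$. It depends continuously and locally on $\mu$. If $\Phi$ straightens $j^*\mu$, then $j\Phi$ straightens $\mu$. So \emph{we may assume that $\varpi=\varpi_0$}.

There is then a unique equivariant family $\Gamma(p,v)\in T^*_pP\otimes V$ with
\[
\rho[Y,v]=dq(Y,\Gamma Y).
\]
Let $Y,Z$ be invariant vector fields on $P$. The section $[Y,Z]_\mu-[Y,Z]$ lies in $\ker\varpi_0$, because $\rho$ preserves brackets and $\rho Y,\rho Z$ project to $L$. It is also $C^\infty(L)$-bilinear in $Y$ and $Z$. Hence it equals $\Omega(Y,Z)_P$ for an equivariant family $\Omega(p,v)\in\wedge^2T_p^*P\otimes\kk$.

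We call $S=(\Gamma,\Omega)$ the \emph{datum} of $\mu$. It is defined on $P\times\overline B_4$, it depends continuously and locally on $\mu$, and it is $0$ for $\mu_0$. For $y,y'\in\kk$ put
\begin{gather*}
Xy=y\cdot v+\Gamma(y_P),\qquad \beta_Yy=\Omega(Y,y_P),\\
c(y,y')=\Omega(y_P,y'_P)-[y,y'].
\end{gather*}
Since $dq(y_\Delta)=0$, we have $\rho[y_P,v]=dq(0,Xy)$. We regard $Xy$ as a vector field on $P\times\overline B_4$ in the direction of $V$. For a vector field $Y$ on $P$ we put $\widehat Y=(Y,\Gamma Y)$.

\begin{lemma}\label{lem:str}
For vector fields $Y,Z$ on $P$ and $y,y'\in\kk$,
\begin{gather*}
[\widehat Y,\widehat Z]=\widehat{[Y,Z]}+X\Omega(Y,Z),\qquad [\widehat Y,Xy]=X\beta_Yy,\\
[Xy,Xy']=Xc(y,y').
\end{gather*}
\end{lemma}

\begin{proof}
The field $[\widehat Y,\widehat Z]-\widehat{[Y,Z]}$ points in the direction of $V$ and is tensorial in $Y,Z$. For invariant $Y,Z$ its image under $dq$ is $\rho([Y,Z]_\mu-[Y,Z])=dq(0,X\Omega(Y,Z))$. This gives the first identity, since $dq$ is injective on $V$.

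Next, $Xy=\widehat{y_P}-y_\Delta$, and the equivariance of $\Gamma$ gives $[y_\Delta,\widehat Y]=\widehat{[y_P,Y]}$. Together with the first identity, this yields the second. Finally $[y_\Delta,Xy']=X[y,y']$, so that
\[
[Xy,Xy']=[\widehat{y_P},Xy']-[y_\Delta,Xy']=X\Omega(y_P,y'_P)-X[y,y'].\qedhere
\]
\end{proof}

Now let $f\colon P\to B_4$ be a map, and let $a$ be a $\kk$-valued $1$-form on $P$. From here on $\Gamma,\Omega,X,\beta,c$ and their derivatives are evaluated along the graph of $f$. We write $\partial$ for the derivative in the variable $v$. Define the \emph{error} $E$ and the \emph{curvature} $R$ by
\begin{align*}
E&=df-\Gamma-Xa,\\
R(Y,Z)&=da(Y,Z)+\Omega(Y,Z)+\beta_Ya_Z-\beta_Za_Y+c(a_Y,a_Z),
\end{align*}
where $a_Y=a(Y)$. Define connections on the trivial bundles over $P$ with fibres $V$ and $\kk$ by
\[
\nabla_Yz=Yz-\partial\Gamma(z)Y-\partial X(z)a_Y,\qquad
\nabla_Yy=Yy+\beta_Yy+c(a_Y,y).
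\]
Let $D$ be their exterior covariant derivatives. The next lemma is the only place where the analysis uses involutivity.

\begin{lemma}\label{lem:bianchi}
For every $\kk$-valued function $y$ on $P$,
\begin{equation}\label{eq:inter}
\nabla_Y(Xy)=X\nabla_Yy+\partial X(E_Y)\,y .
\end{equation}
Moreover,
\begin{equation}\label{eq:bianchi}
DE=-XR .
\end{equation}
\end{lemma}

\begin{proof}
Put $G_Y(p,v)=\Gamma(p,v)Y+X(p,v)a_Y(p)$. Then $df(Y)=G_Y+E_Y$ along the graph, and $\nabla_Yz=Yz-\partial G_Y(z)$. Let $d_P$ denote the differential in $p$ at fixed $v$. Use Lemma~\ref{lem:str} to compute $[Y+G_Y,Xy]$ for constant $y$, and $[Y+G_Y,Z+G_Z]$. Along the graph of $f$ this gives
\begin{gather*}
(d_PX)(Y)y+\partial X(G_Y)y-\partial G_Y(Xy)=X\big(\beta_Yy+c(a_Y,y)\big),\\
d_PG(Y,Z)+\partial G_Z(G_Y)-\partial G_Y(G_Z)=XR(Y,Z).
\end{gather*}
By the chain rule the first line is \eqref{eq:inter} for constant $y$, and the Leibniz rule gives the general case. The chain rule and the second line give
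\begin{align*}
dE(Y,Z)&=-d_PG(Y,Z)-\partial G_Z(G_Y+E_Y)+\partial G_Y(G_Z+E_Z)\\
&=-XR(Y,Z)-\partial G_Z(E_Y)+\partial G_Y(E_Z),
\end{align*}
which is \eqref{eq:bianchi}.
\end{proof}

Our task is to solve $E=0$. Indeed, let $(f_v,a_v)$, for $v\in\overline B_2$, be a smooth equivariant family of solutions. Put
\begin{equation}\label{eq:Phi}
\varphi[p,v]=[p,f_v(p)],\qquad \Phi[Y,v]=[\,Y+a_v(Y)_P\,,\,f_v(p)\,]\quad(Y\in T_pP).
\end{equation}
These maps are well defined by equivariance, and
\[
\rho\Phi[Y,v]=dq\big(Y,\Gamma Y+Xa_v(Y)\big)=dq\big(Y,df_v(Y)\big)=d\varphi\,\rho_0[Y,v].
\]
If the family is $C^1$-close to $(v,0)$, then $\Phi$ is $C^1$-close to the inclusion, and hence is a straightening.

\subsection{An elliptic system on \texorpdfstring{$P$}{P}}

We reduce the equation $E=0$ to a finite-dimensional one. Condition $(\star)$ is not needed for this step.

\begin{prop}\label{prop:kur}
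There exist $r_0>0$ and a neighbourhood $\cV$ of $0$ in the space of data of almost Lie structures with the following property. To every $S\in\cV$, $v\in\overline B_3$ and $b\in\cH\otimes\kk$ with $|b|\le r_0$ one can attach a pair $(f,a)$ such that a)--d) hold. Here $o_S(v,b)\in\cH\otimes V$ denotes the harmonic part of the error $E$ of this pair.
\begin{enumerate}
\item[a)] The pair is smooth in $(p,v,b)$, is $K$-equivariant, and depends continuously on $S$. For $S=0$ and $b=0$ it equals $(v,0)$.
\item[b)] If $S'\in\cV$ agrees with $S$ near the graph of $f$, then the same pair is attached to $(S',v,b)$.
\item[c)] $o_0(v,b)=-b\cdot v+O(|b|^2)$.
\item[d)] If $o_S(v,b)=0$, then $E=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\delta$ be the codifferential on $P$, $\Delta$ the Hodge Laplacian, $\Pi$ the harmonic projection, and $Q=1-\Pi$. Let $L^2_i$ be the Sobolev spaces, with $K$-invariant norms $\|\cdot\|_i$. Fix an integer $s>\frac12\dim P$, so that products are continuous on $L^2_i$ for $i\ge s$.

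We will use a standard fact. For $i\ge s$, the substitution $(F,f)\mapsto F(\cdot,f(\cdot))$ is of class $C^k$ as a map from $C^l\times L^2_i$ to $L^2_i$, provided that $l$ is large enough in terms of $i$ and $k$.

We look for $f=v+\xi$ and $a=b+\alpha$, where $u=(\xi,\alpha)$ lies in $L^2_{s+3}$ and $\Pi u=0$. Fix $l$ such that the substitution of $f$ into $S$ and $\partial S$ is of class $C^1$ into $L^2_{s+3}$. Put
\[
\ve=\|u\|_{s+3}+|b|+\|S\|_{C^l}.
\]
All estimates below are uniform in $v$, for $\ve$ small. The connection forms of $\nabla$ are $O(\ve)$ in $L^2_{s+3}$, and $R$ is $O(\ve)$ in $L^2_{s+2}$.

\smallskip
\emph{Step 1: the system.} Couple $\nabla$ with the Levi-Civita connection of $P$. On forms with values in $V$ or $\kk$ put
\[
\delta_u=-\sum_i\iota_{Y_i}\nabla_{Y_i},\qquad\Delta_u=D\delta_u+\delta_uD,
\]
where $(Y_i)$ is a local orthonormal frame. These operators depend also on $S,v,b$. The operator $\delta_u$ is in general not the adjoint of $D$. We use it because it is built from $\nabla$ alone, so that \eqref{eq:inter} applies to it.

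Fix a circle about $0$ in $\mathbb C$ whose radius is less than the positive eigenvalues of $\Delta$. We have $\Delta_u-\Delta=O(\ve)$ as an operator $L^2_{i+2}\to L^2_i$, for $i=s,s+1$. So on $0$-forms and on $1$-forms we can define the Riesz projections
\[
\Pi_u=\frac1{2\pi\sqrt{-1}}\oint(z-\Delta_u)^{-1}\,dz,\qquad Q_u=1-\Pi_u .
\]
They satisfy $\Pi_u-\Pi=O(\ve)$ as operators $L^2_i\to L^2_{i+2}$. Consequently $Q$ is injective on the image of $Q_u$. Indeed, if $\Pi_u\omega=0$ and $Q\omega=0$, then $\omega=(\Pi-\Pi_u)\omega$, so $\omega=0$.

Put $\lambda=Q_u\delta\alpha$, which is $O(\ve)$ in $L^2_{s+2}$. Consider the system
\begin{equation}\label{eq:system}
\Xi_0:=Q(\delta_uE+X\lambda)=0,\qquad \Xi_1:=QQ_u(\delta_uR+D\lambda)=0 .
\end{equation}
The map $\Xi=(\Xi_0,\Xi_1)$ is of class $C^1$ in $(S,v,b,u)$, with values in $L^2_{s+1}\cap\ker\Pi$. Here $S$ may range over all $C^l$-small pairs $(\Gamma,\Omega)$.

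At $S=0$, $b=0$, $u=0$ the quantities $E,R,\lambda$ vanish. Their linearizations in $(b,u)$ at this point are $d\xi-(b+\alpha)\cdot v$, $d\alpha$ and $\delta\alpha$. Hence $\Xi$ vanishes there, and its linearization in $(b,u)$ is
\[
\big(\delta d\xi-\delta\alpha\cdot v+\delta\alpha\cdot v,\ \delta d\alpha+d\delta\alpha\big)=\Delta u .
\]
The Laplacian is an isomorphism from $L^2_{s+3}\cap\ker\Pi$ to $L^2_{s+1}\cap\ker\Pi$, and $\overline B_3$ is compact. By the implicit function theorem, for small $S$ and $b$ the system \eqref{eq:system} has a unique solution $u$ in a fixed small ball. It satisfies $\|u\|_{s+3}=O(|b|+\|S\|_{C^l})$.

Uniqueness implies b). It also implies equivariance, because the system is equivariant when $S$ is. For $S=0$ the linearization above gives $u=O(|b|^2)$, and c) follows.

\smallskip
\emph{Step 2: regularity.} Write $\Xi=\Delta u+\Xi'$. We claim that if $u\in L^2_{i+1}$, with $i\ge s+2$, then $\Xi'\in L^2_i$.

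First, $z-\Delta_u\colon L^2_{i+1}\to L^2_{i-1}$ is Fredholm of index zero. It is injective for $z$ on our circle by Step 1, hence invertible. So $\Pi_u$ maps $L^2_{i-1}$ to $L^2_{i+1}$. Next, $E-d\xi$, $R-d\alpha$ and the connection forms lie in $L^2_{i+1}$. It follows that
\[
\delta_uE-\delta d\xi,\quad \delta_uR-\delta d\alpha,\quad X\lambda,\quad D\lambda-d\delta\alpha,\quad \Pi_u(\delta_uR+D\lambda)
\]
all lie in $L^2_i$, which proves the claim. The same formulas show that $\Xi'$ is of class $C^k$ in $(S,v,b,u)$, as a map with $u\in L^2_{i+1}$ and values in $L^2_i$, if $S$ is taken in $C^{l'}$ with $l'$ large.

By the implicit function theorem, the solution is a $C^k$ function of $(S,v,b)$ with values in $L^2_{s+3}$ when $l'$ is large. Now apply the identity $u=-\Delta^{-1}\Xi'$ inductively. For all $i$ and $k$, the solution is a $C^k$ function with values in $L^2_i$, provided that $l'$ is large enough. The neighbourhood of $0$ on which it is defined does not depend on $i$ or $k$. This proves a).

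\smallskip
\emph{Step 3: vanishing of the error.} Now let $S$ be the datum of an almost Lie structure, so that Lemma~\ref{lem:bianchi} holds. Put $\eta=\|E\|_{s+2}$. In this step, estimates on forms refer to the norm $\|\cdot\|_s$.

By \eqref{eq:inter}, the operators $DX-XD$ and $\delta_uX-X\delta_u$ have order zero, with coefficients that are $O(\eta)$ in $L^2_{s+2}$. Therefore $\Delta_uX-X\Delta_u$ is $O(\eta)$ as an operator $L^2_{s+2}\to L^2_s$. The identity
\[
(z-\Delta_u)^{-1}X-X(z-\Delta_u)^{-1}=(z-\Delta_u)^{-1}(\Delta_uX-X\Delta_u)(z-\Delta_u)^{-1}
\]
then shows that
\begin{equation}\label{eq:comm}
\Pi_uX-X\Pi_u=O(\eta)\quad\text{as an operator on }L^2_s .
\end{equation}

Put $w=\delta_uE+X\lambda$. The equation $\Xi_0=0$ says that $w$ is constant. Since $\Pi_u\lambda=0$, eq.~\eqref{eq:comm} gives
\[
\Pi_uw=\Pi_u\delta_uE+O(\ve\eta)=O(\eta).
\]
On the other hand $w=\Pi w=\Pi_uw+O(\ve|w|)$. Hence $|w|=O(\eta)$. As $w$ is constant and the connection form is $O(\ve)$, we obtain
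\begin{equation}\label{eq:Dw}
Dw=O(\ve\eta).
\end{equation}

The equation $\Xi_1=0$ implies $Q_u(\delta_uR+D\lambda)=0$, because $Q$ is injective on the image of $Q_u$. Apply $X$, and use \eqref{eq:comm} together with $\delta_uR+D\lambda=O(\ve)$. This gives
\[
Q_uX(\delta_uR+D\lambda)=O(\ve\eta).
\]
By \eqref{eq:inter}, \eqref{eq:bianchi} and \eqref{eq:Dw},
\begin{align*}
X(\delta_uR+D\lambda)&=\delta_u(XR)+D(X\lambda)+O(\ve\eta)\\
&=-\delta_uDE+D(w-\delta_uE)+O(\ve\eta)=-\Delta_uE+O(\ve\eta).
\end{align*}
So $Q_u\Delta_uE=O(\ve\eta)$. Since $Q\Delta=\Delta$, the operator $Q_u\Delta_u-\Delta$ is $O(\ve)$ from $L^2_{s+2}$ to $L^2_s$. We conclude that
\[
\|\Delta E\|_s=O(\ve\eta).
\]

If $\Pi E=0$, the elliptic estimate for $\Delta$ gives $\eta=O(\|\Delta E\|_s)=O(\ve\eta)$. After shrinking $\cV$ and $r_0$, this forces $\eta=0$. This proves d).
\end{proof}

\subsection{Removing the obstruction}

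If $H^1(P;\R)=0$, there is no obstruction, and Thm.~\ref{thm:local} follows from Prop.~\ref{prop:kur} and eq.~\eqref{eq:Phi}. In general we must choose $b$ as a function of $v$.

\begin{proof}[Proof of Thm.~\ref{thm:local}]
Let $e_1,\dots,e_m$ generate the module of equivariant polynomial maps $V\to\cH\otimes V$. By $(\star)$ we can write $e_i=b_i\cdot v$. For $t\in\R^m$ put $b(v,t)=\sum_it_ib_i(v)$, and let $K$ act trivially on $\R^m$.

Choose $t_0>0$ such that $|b(v,t)|<r_0$ for $|v|\le3$ and $|t|\le2t_0$. Choose an invariant function $\zeta$ with compact support in $B_3\times\{|t|<2t_0\}$, equal to $1$ on $\overline B_2\times\{|t|\le t_0\}$. Then
\[
O_S(v,t)=\zeta(v,t)\,o_S\big(v,b(v,t)\big)
\]
is an equivariant map on $V\times\R^m$ that depends continuously on $S$.

By the theorem quoted in \S\ref{sub:model}, the map
\[
T\colon\big(C^\infty(V\times\R^m)^K\big)^m\to C^\infty(V\times\R^m,\cH\otimes V)^K,\qquad Th=\sum_ih_ie_i,
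\]
is onto. It is a continuous linear map of Fr\'echet spaces, so it is open.

By Prop.~\ref{prop:kur}~c) and Taylor's formula,
\[
O_0=-\zeta\sum_it_ie_i+\sum_{i,k}t_it_k\,O^{ik}
\]
with $O^{ik}$ smooth and equivariant. Lifting each $O^{ik}$ through $T$, we find $h^0$ such that $Th^0=O_0$ and, for $|v|\le 2$,
\[
h^0(v,0)=0,\qquad \partial_th^0(v,0)=-\id .
\]
Choose $t_1\le t_0$ such that $\|\partial_th^0+\id\|\le\frac14$ on $\mathcal B=\overline B_2\times\{|t|\le t_1\}$. Let $h$ be invariant and $C^1$-close to $h^0$ on $\mathcal B$. Then $t\mapsto t+h(v,t)$ is a contraction of the ball $\{|t|\le t_1\}$ into its interior. So $h(v,\cdot)$ has a unique zero $t_h(v)$ in this ball. The function $t_h$ is smooth and invariant, it depends continuously on $h$, and $t_{h^0}=0$.

a) Since $T$ is open, for $S$ close to $0$ there is an $h$ close to $h^0$ with $Th=O_S$. Then $o_S(v,b(v,t_h(v)))=0$ for $v\in\overline B_2$. By Prop.~\ref{prop:kur}, the pairs attached to $(S,v,b(v,t_h(v)))$ form a smooth equivariant family $(f_v,a_v)$ of solutions of $E=0$, close to $(v,0)$. Eq.~\eqref{eq:Phi} defines a straightening. We take for $\cU$ an open neighbourhood of $\mu_0$ on which all this holds, and for each $\mu\in\cU$ we fix such an $h$.

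b) Let $S_n\to S$ be the data of $\mu_n\to\mu$. Since $T$ is open, there are $h_n\to h$ with $Th_n=O_{S_n}$. Let $U'$ and $C'$ be the sets of $v\in\overline B_2$ such that $\varphi(q(P\times\{v\}))$ is contained in $U$ and in $C$, respectively. Both are invariant, $U'$ is open in $\overline B_2$, and $C'\subset U'$ is compact. Choose an invariant function $\chi$ on $\overline B_2$, supported in $U'$ and equal to $1$ near $C'$.

For $v\in U'$, Prop.~\ref{prop:kur}~b) shows that $(f_v,a_v)$ is also the pair attached to $(S_n,v,b(v,t_h(v)))$. Its error for $S_n$ is zero, so
\[
\sum_i(h_n)_i\big(v,t_h(v)\big)\,e_i(v)=0\qquad(v\in U').
\]
Therefore the functions
\[
h_n'(v,t)=h_n(v,t)-\chi(v)\,h_n\big(v,t_h(v)\big)
\]
still satisfy $\sum_i(h'_n)_ie_i=O_{S_n}$ on $\mathcal B$. They converge to $h$ on $\mathcal B$, because $h(v,t_h(v))=0$. Moreover $t_{h_n'}=t_h$ wherever $\chi=1$.

Define $\Phi_n$ as in a), using $S_n$ and $t_{h'_n}$. Then $\Phi_n\to\Phi$, and $\Phi_n=\Phi$ over $q(P\times\{\chi=1\})$, which is a neighbourhood of $\varphi^{-1}(C)$.
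\end{proof}

\section{The rigidity theorems}\label{sec:global}

We now glue straightenings over a closed manifold. One gluing argument serves for both theorems.

\subsection{Gluing}

Fix a sequence $\mu_n\to\mu$ of almost Lie structures on $A\to M$, with $M$ closed, and let $\Sigma$ be its module of persistent relations.

\begin{definition}
A \emph{chart} consists of a linear model satisfying $(\star)$, an identification of $\overline N_4$ with a codimension zero submanifold of $M$, an inclusion of $A_0|_{\overline N_4}$ as a subbundle of $A|_{\overline N_4}$, and a projection $r\colon A|_{\overline N_4}\to A_0|_{\overline N_4}$. We require that:
\begin{enumerate}
\item[i)] for every section $\sigma$ of $A$, the section $(\id-r)\sigma$ is the restriction of an element of $\Sigma$;
\item[ii)] the structure $\mu^r=(\rho|_{A_0},\,r[\cdot,\cdot])$ lies in the neighbourhood $\cU$ of Thm.~\ref{thm:local}.
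\end{enumerate}
The \emph{core} of the chart is the open set $\varphi(N_1)$, where $\Phi$ is the straightening of $\mu^r$ given by that theorem.
\end{definition}

By i) we have $\rho r=\rho$. Hence $\mu^r$ is indeed an almost Lie structure, and it presents the restriction of $\cF_\mu$. In particular $\varphi(\overline N_1)$ is a compact union of leaves of $\cF_\mu$.

\begin{prop}\label{prop:glue}
If $M$ is covered by cores of charts, then there are automorphisms $\Psi_n\to\id$ of $A$ with $\rho_n\Psi_n=d\psi_n\,\rho$.
\end{prop}

\begin{proof}
Finitely many cores cover $M$. Replacing $\mu_n$ by $\Psi_n^*\mu_n$, with $\Psi_n\to\id$, changes neither $\mu$ nor $\Sigma$, and so it preserves the charts. The same is true if we change only the brackets of the $\mu_n$, keeping their limit. By induction it suffices to prove the following.

Claim: \emph{Let $C$ be a compact union of leaves of $\cF_\mu$, and suppose that $\rho_n=\rho$ on a fixed neighbourhood of $C$. Given a chart, there are automorphisms $\Psi_n\to\id$ such that the anchor of $\Psi_n^*\mu_n$ equals $\rho$ on a fixed neighbourhood of $C\cup\varphi(\overline N_1)$.}

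Choose a function $\chi$ supported in the given neighbourhood and equal to $1$ on an open set $U\supset C$. Where two almost Lie structures have the same anchor, their brackets differ by a tensor with values in the kernel of the anchor. So we may replace $[\cdot,\cdot]_n$ by $[\cdot,\cdot]_n+\chi([\cdot,\cdot]-[\cdot,\cdot]_n)$. Then $\mu_n=\mu$ on $U$, and still $\mu_n\to\mu$.

Write $\id_A=\sum_i\tau_i\otimes\sigma_i$, with finitely many sections $\tau_i$ of $A^*$ and $\sigma_i$ of $A$. Applying i) to the $\sigma_i$, we obtain endomorphisms $\kappa_n\to\id-r$ of $A|_{\overline N_4}$ with $\rho_n\kappa_n=0$. Replacing $\kappa_n$ by $\kappa_n+\chi(\id-r-\kappa_n)$, we may also assume that $\kappa_n=\id-r$ on $U$. Put
\[
J_n=r+\kappa_n(\id-r).
\]
These automorphisms of $A|_{\overline N_4}$ tend to the identity. They equal the identity on $A_0$, and also over $U$. Furthermore $\rho_nJ_n$ vanishes on $\ker r$. Hence $(J_n^*\mu_n)^r$ is an almost Lie structure on $A_0$ with anchor $\rho_n|_{A_0}$. It tends to $\mu^r$, and it agrees with $\mu^r$ over $U$.

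Apply Thm.~\ref{thm:local}~b) to this sequence and to $C\cap\overline N_4$. We obtain straightenings $\Phi_n\to\Phi$. Over $\varphi(N_2)$, the bundle map $\Phi_n\Phi^{-1}$ is defined on $A_0$ and covers $\theta_n=\varphi_n\varphi^{-1}$.

Fix a metric on $M$ and a connection on $\ker r$. Extend $\Phi_n\Phi^{-1}$ to $\ker r$ by parallel transport along the short geodesic from $x$ to $\theta_n(x)$, and compose the result with $J_n$. This gives bundle maps $\Theta_n\colon A|_{\varphi(N_2)}\to A$ over $\theta_n$ with
\[
\rho_n\Theta_n=d\theta_n\,\rho .
\]
Indeed, on $A_0$ this follows from the definition of a straightening, and on $\ker r$ both sides vanish. Moreover $\Theta_n\to\id$, and $\Theta_n=\id$ at the points of $\varphi(N_2)$ that lie in a fixed neighbourhood of $C$.

It remains to cut $\Theta_n$ off. Write $\theta_n=\exp(Z_n)$ for vector fields $Z_n\to0$. Using a connection on $A$, write $\Theta_n$ as $\id+T_n$ followed by parallel transport along the geodesics defined by $Z_n$, where $T_n\to0$ are endomorphisms. Multiply $Z_n$ and $T_n$ by a function with compact support in $\varphi(N_2)$ that equals $1$ near $\varphi(\overline N_1)$. The same formulas then define automorphisms $\Psi_n\to\id$ of $A$. They equal $\Theta_n$ on a fixed neighbourhood of $\varphi(\overline N_1)$, and they equal the identity on a fixed neighbourhood of $C$. This proves the claim.
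\end{proof}

\subsection{Foliations of compact Lie groupoids}

\begin{thm}\label{thm:grp}
Let $(A,\mu)$ be the Lie algebroid of a compact source-connected Lie groupoid. If $H^1(A,\cN)=0$, then $\mu$ is a rigid presentation. This is the case if the source fibres have zero first Betti number.

In particular, every almost Lie structure on $A$ sufficiently close to $\mu$ presents a foliation diffeomorphic to $\cF_\mu$.
\end{thm}

\begin{proof}
By Prop.~\ref{prop:H1}, the hypothesis means that $(\star)$ holds at every orbit, and this is automatic when the first Betti numbers vanish. Let $\mu_n\to\mu$. By \S\ref{sub:two}~a), each orbit has a neighbourhood on which $(A,\mu)=(A_0,\mu_0)$. Taking $r=\id$ gives a chart whose core contains the orbit. Now apply Prop.~\ref{prop:glue}.
\end{proof}

\subsection{Foliations with compact holonomy covers}

In the next theorem $\cF$ is not assumed to come from a Lie algebroid. We produce charts by rescaling towards the linear model, a device used for Poisson structures in \cite{Ma}.

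\begin{thm}\label{thm:hol}
Let $\cF$ be a singular foliation of a closed manifold. Suppose that every holonomy cover $H_x$ is compact and satisfies $H^1(H_x;\R)=0$. Then $\cF$ is rigid.

More generally, $\cF$ is rigid if its holonomy covers are compact and its linear model at every leaf satisfies $(\star)$.
\end{thm}

\begin{proof}
Let $\mu_n\to\mu$ be presentations on $A$ as in Def.~\ref{def:conv}. By Prop.~\ref{prop:glue}, it suffices to find for each leaf $L$ a chart whose core contains $L$. We use the model of \S\ref{sub:two}~b).

Choose a splitting of the surjection $A|_L\to A_L$, and extend its image to a subbundle $A'$ of $A$ near $L$. For $x\in L$, choose elements of $\Sigma$ whose values at $x$ form a basis of $\ker(A_x\to\cF_x)$. Near $x$ they span a complement to $A'$, and so they define a projection onto $A'$. Glue finitely many of these projections with a partition of unity. The result is a projection $r$ onto $A'$, defined near $L$. Since $\Sigma$ is a module, $r$ satisfies i) on a neighbourhood of $L$.

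Identify a tubular neighbourhood of $L$ with $N$. Extend the isomorphism $A'|_L\cong A_L$ to an isomorphism $A'\cong\pi^*A_L=A_0$. Let $m_\ve$ be the multiplication by $\ve>0$ on $N$, lifted to $\pi^*A_L$ in the obvious way. We claim that $m_\ve^*(\mu^r)\to\mu_0$ on $\overline N_4$ as $\ve\to0$.

It is enough to test this on pull-backs of sections $\sigma,\tau$ of $A_L$. The vector field $\rho\sigma$ is tangent to $L$, so $m_\ve^*(\rho\sigma)$ converges to its linear part, which is $\rho_0\sigma$. The section $m_\ve^*(r[\sigma,\tau])$ converges to the pull-back of $r[\sigma,\tau]|_L$. We have $\rho(r[\sigma,\tau])=[\rho\sigma,\rho\tau]$, and $A'_x\to\cF_x$ is our isomorphism for each $x\in L$. So this restriction is the bracket of $\sigma$ and $\tau$ in $A_L$. The claim follows.

Thus $m_\ve^*(\mu^r)\in\cU$ for small $\ve$. Composing our identifications with $m_\ve$ gives a chart, and its core contains $L$.
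\end{proof}

\begin{remark}
Apply the last proof to the constant sequence. It shows in passing that $\cF$ is isomorphic to its linear model near any leaf whose holonomy cover is compact and whose model satisfies $(\star)$. For such leaves this answers the question raised at the end of \cite{AZ1}.
\end{remark}

\section{A converse, and examples}\label{sec:ex}

\subsection{A criterion for rigidity}

Call an orbit of a compact Lie groupoid \emph{principal} if its isotropy group acts trivially on the normal space. Such orbits exist. For instance, take one whose isotropy group has least dimension and, subject to this, the least number of components.

\begin{thm}\label{thm:iff}
Let $\cG$ be a compact, source-connected, non-transitive Lie groupoid over a connected manifold, with Lie algebroid $(A,\mu)$. Suppose that at some principal orbit the isotropy group acts trivially on the first real cohomology of the source fibre. (This holds if that group is connected.) Then the following are equivalent:
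\begin{enumerate}
\item[a)] $\mu$ is a rigid presentation;
\item[b)] $H^1(A,\cN)=0$;
\item[c)] the source fibres of $\cG$ have zero first Betti number.
\end{enumerate}
If they fail, then $\mu$ is a limit of Lie algebroid structures that have non-compact leaves.
\end{thm}

\begin{proof}
The implications c)$\Rightarrow$b)$\Rightarrow$a) are Prop.~\ref{prop:H1} and Thm.~\ref{thm:grp}. For the rest we adapt the deformation used for regular foliations in \cite{dHF1}.

Suppose that c) fails. The source map is a proper submersion, so all source fibres are diffeomorphic. Hence the model at the given principal orbit has a non-zero $K$-invariant form $\omega\in\cH$. In this model $N=L\times V$, and $V\ne0$ because $\cG$ is not transitive and $M$ is connected. Choose a compactly supported vector field $Z$ on $V$ with a non-compact orbit, and put
\[
\rho_\ve[Y,v]=dq\big(Y,\ve\,\omega(Y)Z(v)\big).
\]
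Keep the bracket of invariant vector fields unchanged. Since $d\omega=0$, this defines a Lie algebroid structure $\mu_\ve$. It agrees with $\mu$ outside a compact subset of $N$, so it extends to $M$, and $\mu_\ve\to\mu$ as $\ve\to0$.

Moving in a leaf of $\mu_\ve$ along a path $\gamma$ in $P$ changes $v$ by the flow of $Z$ for time $\ve\int_\gamma\omega$. The form $\omega$ has a non-zero period, so these integrals take every real value. For $\ve\ne0$, each leaf in $N$ therefore projects onto an orbit of $Z$, and some leaf is non-compact. All leaves of $\mu$ are compact, so a) fails.
\end{proof}

\begin{cor}\label{cor:group}
Let a compact connected Lie group $G$ act non-transitively on a closed connected manifold. Let $X_i$ be the fundamental vector fields of a basis of its Lie algebra, so that $[X_i,X_j]=\sum_kc_{ij}^kX_k$ with constants $c_{ij}^k$. Then $G$ is semisimple if and only if the following holds.

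Let $Y_i$ be vector fields and $\gamma_{ij}^k$ functions, sufficiently close to $X_i$ and $c_{ij}^k$, such that $[Y_i,Y_j]=\sum_k\gamma_{ij}^kY_k$. Then there are a diffeomorphism $\varphi$ and an invertible matrix of functions $(u_{ij})$ with $\varphi_*X_i=\sum_ju_{ij}Y_j$.
\end{cor}

\begin{proof}
We may skew-symmetrize $\gamma_{ij}^k$ in $i,j$, and then $(Y_i,\gamma_{ij}^k)$ is an almost Lie structure. Apply Thm.~\ref{thm:iff} to the action groupoid. Its source fibres are copies of $G$, on whose cohomology translations act trivially. Finally $H^1(G;\R)=0$ exactly when $G$ is semisimple.
\end{proof}

\subsection{Examples}

\begin{eps}\label{eps}
\begin{enumerate}
\item[(i)] Let $\cF$ be a regular foliation of a closed connected manifold, with compact leaves and finite holonomy. Its holonomy groupoid is compact, and the source fibres are copies of the generic leaf. Thm.~\ref{thm:grp} is then the $C^\infty$ form of the theorem of \cite{ER,Ha}.

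\item[(ii)] The groups $SU(2)$ and $U(2)$ act on $S^4\subset\mathbb C^2\oplus\R$ with the same orbits, namely two poles and a family of $3$-spheres. The holonomy covers of the first foliation are quotients of $SU(2)$ by closed subgroups, so it is rigid by Thm.~\ref{thm:hol}.

For the second foliation the holonomy covers are also compact, but the one at a pole is $U(2)$. Choose non-zero $U(2)$-invariant vector fields $Z_n\to0$, normal to the spheres, whose supports avoid the north pole and shrink to it. Add $\sqrt{-1}\,\mathrm{tr}(y)\,Z_n$ to the fundamental field of each $y\in\mathfrak u(2)$. This gives Lie algebra actions whose foliations $\cF_n$ have open leaves.

We have $\cF_n\to\cF$ in the sense of Def.~\ref{def:conv}. Indeed, no generator is redundant at the poles, and near any other point the generators are eventually unchanged. So the second foliation is not rigid. This also shows that in Thm.~\ref{thm:hol} the hypothesis on the holonomy covers cannot be replaced by the same hypothesis on the leaves.

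\item[(iii)] Infinitesimal rigidity is strictly weaker than the vanishing of the Betti number. Let $P=S^2\times_{\Z_2}O(2)\cong S^2\times S^1$, where $\Z_2$ acts by the antipodal map and by a reflection. Then $O(2)$ acts freely on $P$ from the right, and it acts on $H^1(P;\R)=\R$ by the determinant. Let $O(2)$ act on $S^2\subset\R^2\oplus\R$, and take $\cG=(P\times P\times S^2)/O(2)$.

At the two singular orbits $K=O(2)$ and $V=\R^2$. The equivariant polynomial maps $V\to\cH\otimes V$ are those of the form $g(|v|^2)Jv$, where $J$ generates the rotations. So $(\star)$ holds. At the other orbits $K=\Z_2$ acts trivially on $V$ and non-trivially on $\cH$, so there are no non-zero equivariant maps. By Prop.~\ref{prop:H1} and Thm.~\ref{thm:grp}, this presentation is rigid.

\item[(iv)] Consider a Poisson or Dirac structure whose Lie algebroid is integrated by a compact source-connected groupoid, with source fibres of zero first Betti number. Nearby Poisson or Dirac structures, possibly twisted by a nearby closed $3$-form, give nearby Lie algebroid structures. By Thm.~\ref{thm:grp} their foliations are diffeomorphic to the original one, whether or not the structures themselves are isomorphic. This applies to the Cartan--Dirac structure of a compact connected semisimple Lie group, whose leaves are the conjugacy classes.
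\end{enumerate}
\end{eps}

\section{Outlook: regularity and non-compact holonomy}\label{sec:out}

We mention two questions that our arguments leave open.
\begin{itemize}
\item Epstein and Rosenberg work in the $C^1$ topology, whereas our proof uses more derivatives, both in the elliptic system and in the gluing. We do not know whether $C^1$-closeness of the generators and structure functions suffices in Thm.~\ref{thm:grp}.
\item Compactness of the holonomy covers enters through Hodge theory on $P$ and through the invariant theory of $K$. Hamilton's criterion for regular foliations is formulated with tame homotopy operators, and allows non-compact leaves. It would be interesting to find a singular counterpart, for instance for actions of non-compact semisimple groups.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AS} I. Androulidakis and G. Skandalis, The holonomy groupoid of a singular foliation, \emph{J. Reine Angew. Math.} 626 (2009), 1--37.

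\bibitem{AZ1} I. Androulidakis and M. Zambon, Smoothness of holonomy covers for singular foliations and essential isotropy, \emph{Math. Z.} 275 (2013), 921--951.

\bibitem{AZ2} I. Androulidakis and M. Zambon, Holonomy transformations for singular foliations, \emph{Adv. Math.} 256 (2014), 348--397.

\bibitem{CF} M. Crainic and R. L. Fernandes, Stability of symplectic leaves, \emph{Invent. Math.} 180 (2010), 481--533.

\bibitem{CMS} M. Crainic, J. N. Mestre and I. Struchiner, Deformations of Lie groupoids, arXiv:1510.02530.

\bibitem{CS} M. Crainic and I. Struchiner, On the linearization theorem for proper Lie groupoids, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013), 723--746.

\bibitem{De} C. Debord, Longitudinal smoothness of the holonomy groupoid, \emph{C. R. Math. Acad. Sci. Paris} 351 (2013), 613--616.

\bibitem{DT} D. DeTurck, Existence of metrics with prescribed Ricci curvature: local theory, \emph{Invent. Math.} 65 (1981), 179--207.

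\bibitem{ER} D. B. A. Epstein and H. Rosenberg, Stability of compact foliations, in \emph{Geometry and Topology}, Lecture Notes in Math. 597, Springer, 1977, 151--160.

\bibitem{Ha} R. Hamilton, Deformation theory of foliations, unpublished manuscript.

\bibitem{He} J. Heitsch, A cohomology for foliated manifolds, \emph{Comment. Math. Helv.} 50 (1975), 197--218.

\bibitem{dHF1} M. del Hoyo and R. L. Fernandes, On deformations of compact foliations, arXiv:1807.10748.

\bibitem{dHF2} M. del Hoyo and R. L. Fernandes, Riemannian metrics on differentiable stacks, arXiv:1601.05616.

\bibitem{Ku} M. Kuranishi, New proof for the existence of locally complete families of complex structures, in \emph{Proc. Conf. Complex Analysis (Minneapolis, 1964)}, Springer, 1965, 142--154.

\bibitem{LR} R. Langevin and H. Rosenberg, On stability of compact leaves and fibrations, \emph{Topology} 16 (1977), 107--111.

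\bibitem{LLR} C. Laurent-Gengoux, R. Louis and L. Ryvkin, An invitation to singular foliations, arXiv:2407.14932.

\bibitem{Ma} I. M\u{a}rcu\c{t}, Rigidity around Poisson submanifolds, \emph{Acta Math.} 213 (2014), 137--198.

\bibitem{dMSS} M. de Melo, L. Ribeiro dos Santos and I. Struchiner, Reeb stability for singular Riemannian foliations, arXiv:2611.33609.

\bibitem{MR} Min-Oo and E. Ruh, Comparison theorems for compact symmetric spaces, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 12 (1979), 335--353.

\bibitem{MZ} P. Monnier and N. T. Zung, Deformation of singular foliations, 1: Local deformation cohomology, arXiv:1904.06888.

\bibitem{Pa} R. Palais, Equivalence of nearby differentiable actions of a compact group, \emph{Bull. Amer. Math. Soc.} 67 (1961), 362--364.

\bibitem{Po} V. Po\'enaru, \emph{Singularit\'es $C^\infty$ en pr\'esence de sym\'etrie}, Lecture Notes in Math. 510, Springer, 1976.

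\bibitem{Si} K. J. Singh, Stability of fixed points in Poisson geometry and higher Lie theory, arXiv:2210.16256.

\bibitem{Th} W. Thurston, A generalization of the Reeb stability theorem, \emph{Topology} 13 (1974), 347--352.

\end{thebibliography}

\end{document}
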